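\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{teo}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bk}{\Bbbk}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\im}{\mathrm{i}}
\newcommand{\de}{\mathrm{d}}
\newcommand{\pa}{\partial}
\newcommand{\e}{\epsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{\bf On the hypertranscendence of\\ Stokes waves and solitary waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent
{\bf Abstract:} We prove that the classical traveling solutions of the pure gravity water waves equations have no closed form. No regular Stokes wave, of any amplitude and in any depth, and no regular solitary wave satisfies an algebraic differential equation. In deep water the result also covers periodic waves without symmetry and the wave of greatest height. We further prove, in any depth, that the analytic continuation of a regular Stokes or solitary wave has a square root branch point above the crest and infinitely many sheets.
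\\[1mm]
{\it MSC 2020:} 76B15, 76B25, 12H05, 34M15, 30B40.

\tableofcontents

\section{Introduction and main results}

Stokes waves, which are space periodic, and solitary waves are the basic traveling solutions of the pure gravity water waves equations. Their existence is classical, from small amplitude up to the wave of greatest height; see the survey \cite{Survey}.

Much is known about their analyticity. Lewy \cite{Lewy} showed that the free surface is analytic away from stagnation points. Analytic dependence on the amplitude was studied by Nicholls-Reitich \cite{NR} and by Berti-Maspero-Ventura \cite{BMV}. The latter proved that small Stokes waves in deep water form an analytic curve in the space $H^{\sigma,s}$ of periodic functions holomorphic in a strip of any prescribed half-width $\sigma$, with $H^s$ boundary values.

These results do not say {\it which} analytic functions the waves are. Many neighboring problems have explicit solutions: the cnoidal and solitary waves of the KdV equation, Gerstner's rotational wave, the capillary waves of Crapper \cite{Cr} and Kinnersley \cite{Ki}, and the waves with constant vorticity of Hur-Wheeler \cite{HW}.Davies \cite{Da} and Packham \cite{Pa} solved the gravity problem explicitly after a slight change of the boundary condition. For the true irrotational gravity waves no formula has been found since the work of Stokes in 1847.

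\smallskip
The purpose of this paper is to explain why. Theorem \ref{thm:main} states that these waves are {\it hypertranscendental}: like Euler's Gamma function, they satisfy no algebraic differential equation. This excludes, at every single value of the amplitude, any expression built from elementary, elliptic, hypergeometric or Painlev\'e functions, including parametric and implicit ones.

The proof starts from Lewy's observation that Bernoulli's law is a first order differential equation linking the complex velocity $T$ to its mirror image $S$. We show that, if $T$ and $S$ are each transcendental over the differential field generated by the other, then any algebraic differential equation for $T$ is invariant under the whole group of formal diffeomorphisms, acting on the primitive of $T$. This forces the equation to be trivial. The required transcendence is a global property of the wave, and we obtain it by continuing the velocity outside the fluid. Along the way we prove Theorem \ref{thm:sing} on the complex singularities of the waves.

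\smallskip
We use the following notation. The physical variable is $Z=X+\im Y$ and the complex potential is $w=x+\im y$. We set $f^*(w):=\overline{f(\bar w)}$. The symbol $\bk$ denotes either $\bC$ or the ring of entire functions, and $\bk\langle f\rangle$ is the field generated by $\bk$ and $f,f',f'',\ldots$. A function $f$ satisfies an {\it algebraic differential equation over $\bk$} if $P(f,f',\ldots,f^{(n)})=0$ for some nonzero polynomial $P$ with coefficients in $\bk$. Equivalently, $\bk\langle f\rangle$ has finite transcendence degree over the fraction field of $\bk$. Over $\bC$, allowing coefficients polynomial in the independent variable gives the same class of functions. A function outside this class is called {\it hypertranscendental}.

\subsection{Hypertranscendence}

\noindent{\bf The steady water waves equations.}
In the frame moving with the wave, the fluid occupies $\{Y<\eta(X)\}$ in deep water and $\{0<Y<\eta(X)\}$ in finite depth, where we normalize the flux to $1$. The complex potential $w(Z)$ maps the fluid conformally onto $\{y<0\}$, respectively $\{-1<y<0\}$, and the free surface onto $\{y=0\}$. We denote by $Z(w)$ the inverse map and by
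$$
R(w):=1/Z'(w)
$$
the complex velocity. It is bounded and continuous up to the boundary, and $\Re R>0$ in the fluid. It is real on the bed in finite depth, and tends to a constant $c>0$ as $y\to-\infty$ in deep water. Bernoulli's law is
\begin{equation}\label{Bern}
|R|^2+2g\Im Z=B \qquad\text{at } y=0\,,
\end{equation}
where $g>0$ is the gravity and $B$ is a constant. A point of the surface is {\it regular} if $\Re R>0$ there, and a wave is regular if all the points of its surface are. Near a regular point $\eta$ is analytic and $R$ extends holomorphically \cite{Lewy}.

A {\it Stokes wave} is periodic, even, and strictly decreasing from the crest $X=0$ to the next trough. We consider three classes of waves.
\begin{itemize}
\item[(D)] Non flat periodic waves in deep water, with $\sup|\arg R|<\pi/2$ and at most finitely many non regular points per period. No symmetry is assumed. This class contains all the regular non flat periodic waves and the Stokes wave of greatest height \cite{AFT}.
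\item[(F)] Regular Stokes waves in finite depth.
\item[(S)] Regular solitary waves: $\eta\not\equiv1$, $\eta\to1$ and $R\to1$ at infinity, and $g<1$ (supercritical speed).
\end{itemize}

\noindent{\bf Three classical facts.}
In finite depth the {\it flow force}
$$
\mathcal F:=\int_0^{\eta(X)}\Big(\frac B2-gY-\frac{|R|^2}2+(\Re R)^2\Big)\de Y
$$
does not depend on $X$. We also set $\Phi(d):=\frac1{2d}+\frac{Bd}2-\frac{gd^2}2$ for $d>0$. We shall use the following known results.
\begin{itemize}
\item[(C1)] (Craig-Sternberg \cite{CS}) A solitary wave is even, after a translation. Moreover $\eta>1$, and $\eta-1$, $\eta'$ decay exponentially.
\item[(C2)] (Keady-Norbury \cite{KN}, Benjamin \cite{Be}) For a wave of class (F) the function $\Phi$ has two critical points $d_-<d_+$, and
\begin{equation}\label{BL}
\eta(0)\geq d_+\,,\qquad \mathcal F\leq\Phi(d_+)\,.
\end{equation}
\item[(C3)] (Amick \cite{Am}; see also \cite{SW}) In any depth, the inclination of a regular Stokes wave is less than $31.15^\circ$. We only use the consequence $|\eta'|<11/18$.
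\end{itemize}

Our main result is the following.

\begin{teo}\label{thm:main}
{\bf (Hypertranscendence)} Consider a wave of class {\rm (D)}, {\rm (F)} or {\rm (S)}.
\begin{enumerate}
\item There is no nonzero polynomial $P$ such that
$$
P\big(X,\eta(X),\eta'(X),\ldots,\eta^{(n)}(X)\big)=0
$$
on an interval of regular points. The functions $w(Z)$, $Z(w)$ and, in finite depth, the velocity along the bed are hypertranscendental as well.
\item For a regular Stokes wave, in finite or infinite depth, $Z(w)$ satisfies no algebraic differential equation whose coefficients are arbitrary entire functions of $w$.
\end{enumerate}
\end{teo}

The proof is given in Section \ref{sec:hyper}. We add some comments.
\\[1mm]
1. {\it No closed form.} The solutions of algebraic differential equations include the algebraic, elementary, elliptic, Bessel, hypergeometric, Lambert and Painlev\'e functions. They form a class closed under algebraic operations, differentiation, integration, composition and inversion \cite{Ru}. Hence no arc of the free surface can be parametrized by functions obtained in this way. Item 2 also excludes formulas for $Z(w)$ which are differentially algebraic over meromorphic functions of $w$, such as $\Gamma$ or $\zeta$.
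\\[1mm]
2. {\it No exact local model.} A polynomial partial differential equation of any order, integrable or not, whose traveling wave reduction is nontrivial, has none of these waves among its solutions. The Fourier coefficients of a regular Stokes wave satisfy no linear recurrence with polynomial coefficients, since such a recurrence gives a differential equation.
\\[1mm]
3. {\it Earlier work.} The first hypertranscendence theorem is H\"older's \cite{Ho} for the Gamma function. There is now a general theory for linear difference equations \cite{HS,ADH}. It does not apply to \eqref{Bern}, which in finite depth is a nonlinear differential-difference equation. We are not aware of a previous result of this type for water waves.
\\[1mm]
4. {\it What is not covered.} We do not treat the waves of greatest height in finite depth, nor waves which are neither periodic nor solitary. In finite depth, periodic waves other than Stokes waves are not treated either.

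\subsection{Complex singularities}

The second result describes the continuation of the wave along the vertical through the crest, which we place at $w=0$.

\begin{teo}\label{thm:sing}
{\bf (Branch points)} Consider a regular Stokes wave, in finite or infinite depth, or a wave of class {\rm (S)}. There exist $v,\sigma_*\in(0,\infty)$ such that:
\begin{enumerate}
\item $R$ extends holomorphically along $[0,\im v)$ and has a square root branch point at $\im v$, where it vanishes like $(w-\im v)^{1/2}$;
\item the function $\rho(t):=R(\im v\sin t)$ extends meromorphically along the half line $t\geq0$. Its zeros are $\frac\pi2+2k\pi$ and its poles are $\frac{3\pi}2+2k\pi$, $k=0,1,\ldots$, and they are all simple. It takes infinitely many values at the points $k\pi$. Thus the Riemann surface of $R$ has infinitely many sheets;
\item the profile $\eta$ extends holomorphically along $[0,\im\sigma_*)$ and has an algebraic branch point at $\im\sigma_*$.
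\end{enumerate}
\end{teo}

This theorem is proved in Section \ref{sec:cont}.
\\[1mm]
1. The square root singularity was predicted by Grant \cite{Gr} and studied by Tanveer \cite{Ta}. In deep water Plotnikov-Toland \cite{PT1,PT2} continued the wave rigorously to a slit domain, and we claim no novelty for item 1 in that case. The picture in item 2 is due, in deep water, to Lushnikov \cite{Lu}, who obtained it by series expansions and numerical continuation; see also Crew-Trinh \cite{CT}. Our contribution is a proof for all amplitudes and depths, solitary waves included.
\\[1mm]
2. By item 3, a Stokes wave does not belong to $H^{\sigma,s}$ for $\sigma>\sigma_*$. Hence the amplitude threshold in \cite{BMV} cannot be taken independent of $\sigma$.
\\[1mm]
3. Theorem \ref{thm:sing} does not imply Theorem \ref{thm:main}. The Lambert function, for instance, has infinitely many sheets and solves a first order algebraic differential equation.

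\section{Continuation across the free surface}\label{sec:cont}

We first write Bernoulli's law as a differential equation, following \cite{Lewy}.
\\[1mm]
{\bf The Abel equation.} Near a regular point of the real axis we set
$$
T:=R\,,\qquad S:=R^*\,,\qquad \Pi:=ST\,.
$$
For real $w$ we have $S=qe^{\im\theta}$, $T=qe^{-\im\theta}$ and $\Pi=q^2=B-2g\eta$, where $q$ is the speed of the fluid and $\tan\theta=\eta'$. Differentiating \eqref{Bern} we obtain
\begin{equation}\label{ST}
(ST)'=\im g\Big(\frac1T-\frac1S\Big)\,,
\end{equation}
that is
\begin{equation}\label{Abel}
\Pi'=\im g\Big(\frac S\Pi-\frac1S\Big)\,.
\end{equation}
The coefficient $S$ is holomorphic and nonzero in the mirror image of the fluid. In finite depth, Schwarz reflection across the bed gives $S(w)=R(w-2\im)$.

For the rest of this section the wave is as in Theorem \ref{thm:sing}. By symmetry $r(y):=R(\im y)$ is positive in the fluid. On the imaginary axis \eqref{Abel} becomes
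\begin{equation}\label{axis}
\frac{\de\Pi}{\de y}=g\Big(\frac1S-\frac S\Pi\Big)\,,\qquad S=r(-y)\,,\qquad r(y)=\frac\Pi S\,.
\end{equation}
In deep water $S$ is known and positive for all $y\geq0$. In finite depth $r$ is even about $y=-1$, so that $S=r(y-2)$ and \eqref{axis} is solved by steps. In both cases $r$ continues as a positive analytic function as long as $\Pi>0$.

\begin{lem}\label{lem:zero}
There is $v\in(0,\infty)$ such that $\Pi>0$ on $[0,v)$ and $\Pi\to0$ as $y\to v^-$.
\end{lem}

\begin{proof}
By \eqref{axis}, $\Pi$ cannot blow up at a finite $y$, and it decreases when it is small. So it suffices to exclude that $\Pi>0$ for all $y\geq0$. Suppose this is the case.
\\[1mm]
{\it Deep water.} Let $\Lambda$ be the period in $w$. By the maximum principle $\theta=-\arg R$ is negative for $0<x<\Lambda/2$, $y<0$. Hopf's lemma gives $\pa_y\log r=\pa_x\theta<0$ on the axis. Hence $S$ is strictly increasing for $y\geq0$. The constant $S(0)^2=\Pi(0)$ is then a supersolution of \eqref{axis}, and $\Pi\leq S(0)^2$. For $y\geq1$ we get
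$$
\frac{\de\Pi}{\de y}\leq g\Big(\frac1{S(1)}-\frac{S(1)}{S(0)^2}\Big)<0\,,
$$
contradicting $\Pi>0$.
\\[1mm]
{\it Finite depth.} Put $H(y):=\frac12\int_{y-2}^y r^{-1}$, so that $H(0)=\eta(0)$. Then
\begin{equation}\label{integrals}
\Pi+2gH=B\,,\qquad \frac14\int_{y-2}^y r+\frac{BH}2-\frac{gH^2}2=\mathcal F\,.
\end{equation}
Indeed both identities hold at $y=0$. The first left hand side is constant by \eqref{axis}, and the derivative of the second one is $\frac14(T-S)+\frac14ST(T^{-1}-S^{-1})=0$. By the Cauchy-Schwarz inequality
\begin{equation}\label{CSineq}
\Phi(H(y))\leq\mathcal F\,,
\end{equation}
and the inequality is strict because $r$ is not constant on any interval.

The bounds \eqref{BL} hold for solitary waves too. In that case $d_-=1$, $\mathcal F=\Phi(1)$, and $\Phi$ increases on $[1,d_+]$. Then $\eta(0)>1$ and \eqref{CSineq} give $\eta(0)>d_+$.

By \eqref{BL} and the strict inequality \eqref{CSineq}, $H$ never equals $d_+$. Hence $H>d_+$ for all $y\geq0$. This gives $\Phi'(H)<0$, which by \eqref{integrals} means $\Pi H^2<1$. With $\ell:=-\log r$, Jensen's inequality yields
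$$
\ell(y)+\ell(y-2)=-\log\Pi>2\log H\geq\int_{y-2}^y\ell\,.
$$
Therefore the function $J(y):=\frac12\int_{-1}^1(1-t^2)\,\ell(y-1+t)\,\de t$ satisfies
$$
J''(y)=\ell(y)+\ell(y-2)-\int_{y-2}^y\ell>0\,.
$$
Since $\ell$ is even about $-1$ we have $J'(0)=0$, and so $J\to+\infty$. But $\ell\leq e^\ell$ gives $J\leq H<B/(2g)$, a contradiction.
\end{proof}

\noindent{\bf Proof of Theorem \ref{thm:sing}.}
The function $S$ is holomorphic and nonzero near $\im v$. By \eqref{Abel}, the inverse function $w(\Pi)$ solves
$$
\frac{\de w}{\de\Pi}=\frac{\Pi}{\im g\,\big(S(w)-\Pi/S(w)\big)}\,,
$$
whose right hand side is holomorphic at $(\Pi,w)=(0,\im v)$. Hence $w-\im v=\Pi^2/(2\im gS(\im v))+O(\Pi^3)$, proving item 1.

We now put $w=\im v\sin t$. The function $r$ is positive and analytic on $[-v,v)$. Thus $\rho(t)=r(v\sin t)$ is positive and analytic on $(-\frac{3\pi}2,\frac\pi2)$. By item 1 it extends analytically across $\frac\pi2$ with a simple zero. Equation \eqref{axis} becomes
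\begin{equation}\label{delay}
\frac{\de\Pi}{\de t}=gv\Big(\frac{\cos t}{S}-\frac{S\cos t}{\Pi}\Big)\,,\qquad S(t)=\rho(t-\pi)\,,\qquad \rho=\frac\Pi S\,,
\end{equation}
and $\Pi<0$ just to the right of $\frac\pi2$. We solve \eqref{delay} for $t>\frac\pi2$ by steps of length $\pi$. The inductive hypothesis is that $S$ has the sign of $-\cos t$, and that its zeros and poles are simple and lie among the zeros of $\cos t$. This holds on $(\frac\pi2,\frac{3\pi}2]$.

Under this hypothesis $S^{-1}\cos t$ and $S\cos t$ are analytic and nonpositive. Hence $\Pi$ continues analytically, and is strictly decreasing and negative. Then $\rho=\Pi/S$ has the sign of $\cos t$. It has a simple pole at each zero of $S$ and a simple zero at each pole of $S$. This closes the induction. The numbers $\Pi(k\pi)=\rho(k\pi)\rho((k-1)\pi)$, $k\geq1$, are all different, and item 2 follows.

Finally, along the same path, the continuations of the coordinates of the free surface satisfy
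$$
\frac{\de X}{\de t}=\frac{\im v}2\Big(\frac{\cos t}\rho+\frac{\cos t}S\Big)\,,\qquad \eta=\frac{B-\Pi}{2g}\,.
$$
The bracket is positive on $[0,\frac\pi2]$ and negative at $\frac{3\pi}2$. Let $t_*$ be its first zero and $\im\sigma_*:=X(t_*)$. At $t_*$ we have $\de X/\de t=0$ while, by \eqref{delay}, $\de\eta/\de t\neq0$. This proves item 3.
\qed

\smallskip
We record a consequence of the proof. For $t\in[0,\pi]$ we have $S=r(-v\sin t)$, so $S$ returns to its initial germ at $t=\pi$. Thus continuation along a loop based at $w=0$, which encircles $\im v$, leaves $S$ unchanged and turns $\Pi$ into a {\it second solution} $\Pi_2$ of \eqref{Abel}, with
\begin{equation}\label{second}
\Pi_2(0)<0<\Pi(0)\,.
\end{equation}

\section{Hypertranscendence of the waves}\label{sec:hyper}

Theorem \ref{thm:main} follows from two propositions. The first is local and algebraic.

\begin{prop}\label{prop:crit}
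{\bf (Criterion)} Let $S,T$ be holomorphic and nonzero in a disc, and satisfy \eqref{ST}. Assume that $T$ is transcendental over $\bk\langle S\rangle$ and that $S$ is transcendental over $\bk\langle T\rangle$. Then $T$ satisfies no algebraic differential equation over $\bk$.
\end{prop}

The second uses the global properties of the wave.

\begin{prop}\label{prop:trans}
{\bf (Transcendence)} There is a regular point near which $\Pi$ is transcendental over $\bk\langle S\rangle$, in each of the following cases:
\begin{itemize}
\item[(a)] the wave is of class {\rm (D)} and $\bk=\bC$;
\item[(b)] the wave is a regular Stokes wave, in any depth, and $\bk$ is the ring of entire functions;
\item[(c)] the wave is of class {\rm (S)} and $\bk=\bC$.
\end{itemize}
\end{prop}

We first show how they give the main theorem.

\smallskip
\noindent{\bf Proof of Theorem \ref{thm:main}.}
By Proposition \ref{prop:trans}, $T=\Pi/S$ is transcendental over $\bk\langle S\rangle$. The map $f\mapsto f^*$ preserves $\bk$, commutes with $\de/\de w$ and exchanges $S$ and $T$. Hence $S$ is transcendental over $\bk\langle T\rangle$. By Proposition \ref{prop:crit} and analytic continuation, $R$ satisfies no algebraic differential equation over $\bk$, either in the fluid or near any regular point. In case (b) this holds a fortiori over $\bC$. Since $R=1/Z'$, the statements on $Z(w)$ follow.

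Suppose that $\eta$ satisfies an equation as in item 1. Along the surface
$$
h:=\frac{\de w}{\de X}=\sqrt{(B-2g\eta)(1+\eta'^2)}\,,\qquad R=\frac h{1+\im\eta'}\,.
$$
The field $\bC(X,h,\eta,\eta',\ldots)$ has finite transcendence degree, contains $R$, and is stable under $\de/\de w=h^{-1}\de/\de X$. So $R$ satisfies an algebraic differential equation over $\bC$, a contradiction.

The same argument applies to $w(Z)$, because $R=\de w/\de Z$ and $\de/\de w=R^{-1}\de/\de Z$. The velocity along the bed is the restriction of $\de w/\de Z$ to the real line.
\qed

\paragraph{Proof of Proposition \ref{prop:crit}: the group of formal diffeomorphisms.}
Fix any point $w_0$ of the disc and put $z:=\im g(w-w_0)$, $\pa:=\de/\de z$. We regard $S$, $T$ and the elements of $\bk$ as formal power series in $z$. Equation \eqref{ST} says that $(s,t)=(S,T)$ solves
\begin{equation}\label{st}
\pa(st)=\frac1t-\frac1s\,.
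\end{equation}
Let $\mathfrak p_S$ be the set of differential polynomials over $\bk$ which vanish at $S$. Let $\cV_S$ be the set of invertible elements of $\bC[[z]]$ at which all the members of $\mathfrak p_S$ vanish. Define $\mathfrak p_T$ and $\cV_T$ in the same way. An invertible series which is a coefficientwise limit of elements of $\cV_S$ belongs to $\cV_S$, and likewise for $\cV_T$.

Exchanging $s$ and $t$ in \eqref{st} only changes the sign of $\pa$. Therefore Steps 1 and 2 below also hold with $S$ and $T$ exchanged.
\\[1mm]
{\it Step 1. If $s,t$ are invertible series solving \eqref{st} and $s\in\cV_S$, then $t\in\cV_T$.}

By \eqref{st}, $\pa t=(t^{-1}-s^{-1}-t\,\pa s)/s$. We use this identity to eliminate the derivatives of $t$. For each differential polynomial $P$ we find an integer $m$ and differential polynomials $P_k$ over $\bk$ such that
$$
P(t)=(st)^{-m}\sum_k P_k(s)\,t^k
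$$
for {\it every} solution of \eqref{st}. Let $P\in\mathfrak p_T$ and take $(s,t)=(S,T)$. Since $T$ is transcendental over $\bk\langle S\rangle$, all the $P_k$ belong to $\mathfrak p_S$. Hence $P(t)=0$ whenever $s\in\cV_S$.
\\[1mm]
{\it Step 2. If $s\in\cV_S$ and $a\in\bC\setminus\{0\}$, then $as\in\cV_S$ and $1/s\in\cV_T$.}

For $\e\in\bC$ let $p,\tilde p\in\bC[[z]]$ be the solutions of
$$
\pa p=\e^2\frac sp-\frac\e s\,,\quad p(0)=1\,,\qquad\qquad
\pa\tilde p=\e^2\frac sp-\frac{\e p}{s\tilde p}\,,\quad \tilde p(0)=a\,.
$$
Their coefficients are polynomials in $\e$, and $p=1$, $\tilde p=a$ for $\e=0$. For $\e\neq0$ put $t:=p/(\e s)$ and $\tilde s:=s\tilde p/p$. Both $(s,t)$ and $(\tilde s,t)$ solve \eqref{st}. Applying Step 1 twice, $t\in\cV_T$ and $\tilde s\in\cV_S$. Letting $\e\to0$ we get $as\in\cV_S$.

By symmetry $\cV_T$ is also invariant under multiplication by nonzero constants. Thus $p/s=\e t\in\cV_T$, and in the limit $1/s\in\cV_T$.
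\\[1mm]
{\it Step 3. If $f\in\cV_T$ and $a\in\bC$, then $\big(1+a\int_0^zf\big)f\in\cV_T$.}

We may assume $a\neq0$. By Step 2, $s:=1/f\in\cV_S$. Let $u$ solve
$$
\pa(su)=\frac{\e^3}u-\frac1s\,,\qquad s(0)u(0)=-\frac1a\,.
$$
For $\e\neq0$ the pair $(\e s,\e^{-2}u)$ solves \eqref{st}, so $u\in\cV_T$ by Steps 1 and 2. As $\e\to0$ we have $u\to-\big(a^{-1}+\int_0^zf\big)f$. We conclude by multiplying by $-a$.
\\[1mm]
{\it Step 4. Conclusion.} Let
$$
\cW:=\Big\{F=\sum_{k\geq1}F_kz^k\ :\ \pa F\in\cV_T\Big\}\,.
$$
This set is not empty, and $F_1\neq0$ on it. By Steps 2 and 3 it is invariant under $F\mapsto aF$, $a\neq0$, and under the maps $\phi_a(F):=F+aF^2$.

Let $I\subset\bC[F_1,F_2,\ldots]$ be the ideal of the polynomials vanishing on $\cW$. Consider the derivations
$$
(L_nQ)(F):=\frac{\de}{\de a}Q(F+aF^n)\Big|_{a=0}\,,\qquad n\geq1\,,
$$
which satisfy $[L_m,L_n]=(n-m)L_{m+n-1}$. Clearly $L_1$ and $L_2$ preserve $I$. So does $L_3$, because
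$$
\phi_a\circ\phi_{-a}(F)=F-2a^2F^3+a^3F^4\,.
$$
Taking commutators with $L_2$, we find that every $L_n$ preserves $I$.

If $Q\in I$ depends only on $F_1,\ldots,F_n$, then $L_nQ=F_1^n\,\pa Q/\pa F_n$. Since $F_1\neq0$ on $\cW$, it follows that $\pa Q/\pa F_n\in I$. Starting from a nonzero $Q\in I$, and differentiating repeatedly in its last variable, we would find a nonzero constant in $I$. Therefore $I=\{0\}$.

Finally let $P\in\mathfrak p_T$. The value of $P(\pa F)$ at $z=0$ is an element of $I$. Hence all the coefficients of $P$ vanish at $w_0$. As $w_0$ is arbitrary, $P=0$.
\qed

\paragraph{Proof of Proposition \ref{prop:trans}: counting the conjugates.}
Put $K:=\bk\langle S\rangle$. Suppose that $\Pi$ is algebraic over $K$, with minimal polynomial $M$. A derivation extends in only one way to an algebraic extension. Therefore {\it every root of $M$, in any differential field containing $K$, solves \eqref{Abel}}. In particular, if $K$ embeds in an algebraically closed differential field in which \eqref{Abel} has at most one solution, then $\Pi\in K$.

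We shall also use that the difference $D$ of two solutions $\Pi_a,\Pi_b$ of \eqref{Abel} satisfies
\begin{equation}\label{diff}
D'=-\frac{\im gS}{\Pi_a\Pi_b}\,D\,.
\end{equation}

\smallskip
\noindent\underline{Case (a).}
Suppose that $\Pi$ is algebraic over $K$ near every regular point. Let $\Lambda$ be the period in $w$, $k:=2\pi/\Lambda$ and $\zeta:=e^{\im kw}$. Then $S$ is a holomorphic function of $\zeta$ in the unit disc, equal to $c>0$ at $\zeta=0$. So $K$ embeds in the algebraically closed field of Puiseux series in $\zeta$, with derivation $\im k\zeta\,\de/\de\zeta$.

Consider a Puiseux solution of \eqref{Abel} with leading exponent $\mu$. If $\mu<0$, only the left hand side has a pole. If $\mu>0$, only the right hand side has one. Hence $\mu=0$, and the constant term of the solution is $c^2$. If two solutions differed, with difference of leading exponent $\nu>0$, then \eqref{diff} would give $k\nu=-g/c^3$, which is absurd.

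Thus there is at most one Puiseux solution. It follows that a single element $\widetilde\Pi\in K$ coincides with $\Pi$ near all the regular points. It is meromorphic in $\{y>0\}$ and bounded as $y\to+\infty$. It has no poles, because at a pole the right hand side of \eqref{Abel} would be holomorphic.

It is also bounded near the real axis. Indeed, where $|\widetilde\Pi|\geq1$, equation \eqref{Abel} gives $|\pa_y\widetilde\Pi|\leq C/|S|$. Since $\sup|\arg R|<\pi/2$,
$$
\int_0^1\frac{\de y}{|S(x+\im y)|}\leq C\int_0^1\Re Z'(x-\im y)\,\de y=C\Im\big(Z(x)-Z(x-\im)\big)\leq C'\,.
$$
We integrate along the verticals issuing from regular points, where $\widetilde\Pi=q^2$ is bounded, and obtain the claim.

Now $\widetilde\Pi$ is real at the regular points. By reflection, and by removing the isolated singularities, it extends to a bounded entire function. Therefore $B-2g\eta$ is constant and the wave is flat, a contradiction.

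\smallskip
\noindent\underline{Case (b).}
We continue the second solution $\Pi_2$ of \eqref{second} along the positive real axis. Put $u:=\Pi_2/q^2$ and $m:=\tan\theta$. By (C3), $m>-11/18$. Both $\Pi_2$ and $q^2$ solve \eqref{Abel}, with $S=qe^{\im\theta}$, and so
\begin{equation}\label{equ}
\frac{\de u}{\de x}=\frac{g\cos\theta}{q^3}\,V\,,\qquad V:=\frac{\im-m}u-\im+m(2u-1)\,.
\end{equation}
Writing $u=a+\im b$, we have
$$
\Re V=\frac{b-ma}{|u|^2}+m(2a-1)\,,\qquad \Im V=\frac{a+mb}{|u|^2}-1+2mb\,.
$$
We claim that $u(x)$ exists for all $x>0$ and lies in the region
$$
\mathcal D:=\big\{\,b<0\,,\ \ 2a+b<0\,,\ \ a<\tfrac12\,\big\}\,.
$$
The vector $V$ points strictly into $\mathcal D$ at all the boundary points other than $0$:
\begin{itemize}
\item on $b=0$, $a<0$, we have $\Im V=a^{-1}-1<0$;
\item on $a=\frac12$, $b\leq-1$, we have $\Re V=(b-\frac m2)/|u|^2<0$;
\item on $u=\lambda(1-2\im)$, $0<\lambda\leq\frac12$, we have
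$$
2\Re V+\Im V=-\frac{3+4m}{5\lambda}-2m-1\leq-\frac{11+18m}5<0\,.
$$
\end{itemize}
Since $u(0)<0$, the solution enters $\mathcal D$ and remains there as long as it exists. It cannot blow up, because $V$ grows linearly. If it reached $0$ at a point $x_1$, then \eqref{equ} would give
$$
u(x)^2=(x_1-x)\big(C\,(m(x_1)-\im)+o(1)\big)\,,\qquad C>0\,.
$$
But for $u\in\mathcal D$ the square $u^2$ avoids the open convex sector generated by $1$ and $(1-2\im)^2=-3-4\im$. This sector contains $m-\im$, as $m>-3/4$. The claim is proved.

In particular $\Pi_2(x)$ is not real for any $x>0$. Let $\Lambda$ be the period in $w$. The values $\Pi_2(n\Lambda)$, $n\geq0$, are all different. Otherwise, by uniqueness for the periodic equation \eqref{Abel}, the real value $\Pi_2(0)$ would be taken again.

The germ of $\Pi_2(\cdot+n\Lambda)$ at $0$ is obtained from $\Pi$ by continuation along a loop: go to $-n\Lambda$ along the real axis, encircle the branch point $-n\Lambda+\im v$, and return along the real axis. This loop leaves $S$ and all entire functions unchanged, and thus fixes $K$. Hence $M$ has infinitely many roots, a contradiction.

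\smallskip
\noindent\underline{Case (c).}
By \eqref{second}, $\Pi$ and $\Pi_2$ are two different roots of $M$. So $\Pi\notin K$.

Let $\mathbb A$ be the algebraic closure of $\bC(x)$. Let $\mathbb F$ be the field of formal series $\sum_{\mu\in\bR}c_\mu(x)e^{-\mu x}$, with $c_\mu\in\mathbb A$ and well ordered support, endowed with the termwise derivation. It is algebraically closed \cite{ML}. By Lemma \ref{lem:tail} below, $K$ embeds in $\mathbb F$, and $S$ is mapped to $1$ plus terms with $\mu>0$. It remains to show that \eqref{Abel} has at most one solution in $\mathbb F$.

Let $c(x)e^{-\mu x}$ be the leading term of a solution. If $\mu<0$, the left hand side of \eqref{Abel} contains $(c'-\mu c)e^{-\mu x}$. This term is nonzero because $e^{\mu x}$ is not algebraic, and nothing on the right hand side balances it. If $\mu>0$, the leading term of $S/\Pi$ is not balanced. Hence $\mu=0$ and
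$$
c'=\im g\,(c^{-1}-1)\,.
$$
If $c$ were not constant, we would have $\im g\,\de x=c\,\de c/(1-c)$ on its compact Riemann surface. The left hand side is exact, while the right hand side has a nonzero residue at the points where $c=1$. So $c$ is constant, and $c=1$.

If two solutions differed, the leading term $d(x)e^{-\nu x}$ of their difference would satisfy $d'=(\nu-\im g)d$, by \eqref{diff}. Since $\nu$ is real and $g\neq0$, this equation has no nonzero algebraic solution. Therefore $\Pi\in K$, a contradiction.
\qed

\appendix

\section{The tail of a solitary wave}

We prove that a differential polynomial in $S$ is determined by its asymptotic expansion at $+\infty$. The last step is the Phragm\'en-Lindel\"of argument used by Ilyashenko \cite{Il} for Dulac series.

\begin{lem}\label{lem:tail}
For a wave of class {\rm (S)}, the function $S$ has an asymptotic expansion
$$
\widehat S=1+\sum_{j\geq1}p_j(x)e^{-\mu_jx}\qquad\text{as } x\to+\infty\,,
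$$
with polynomials $p_j$ and real exponents $0<\mu_1<\mu_2<\cdots\to\infty$. It can be differentiated term by term. If $P$ is a differential polynomial over $\bC$ and $P(\widehat S)=0$, then $P(S)=0$. Thus $S\mapsto\widehat S$ extends to an embedding of differential fields $\bC\langle S\rangle\to\mathbb F$.
\end{lem}

\begin{proof}
{\it Integral equations.} On the real axis write $S=e^{\tau+\im\theta}$. By \eqref{ST},
$$
\tau'=-g\theta+N\,,\qquad N=\mathcal N(\tau,\theta):=g\big(\theta-e^{-3\tau}\sin\theta\big)\,.
$$
The function $\mathcal N$ is entire and vanishes to second order at the origin. Since $\log R$ is holomorphic in the strip and real on the bed, the Fourier transforms are related by $\hat\theta(k)=-\im\tanh(k)\,\hat\tau(k)$. Therefore $(k\coth k-g)\hat\theta=-\hat N$, and
\begin{equation}\label{inteq}
\theta=-G*N\,,\qquad \tau(x)=\int_x^\infty(g\theta-N)\,,
\end{equation}
where $G$ is the inverse Fourier transform of $(k\coth k-g)^{-1}$. As $0<g<1$, the residue theorem gives
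$$
G(x)=\sum_{j\geq1}a_je^{-\kappa_j|x|}\,,\qquad a_j=\frac{\kappa_j}{\kappa_j^2+g^2-g}>0\,,
$$
where $\kappa_j\in\big((j-1)\pi,(j-\frac12)\pi\big)$ are the positive roots of $\kappa\cot\kappa=g$. Note that $\sum_ja_j/\kappa_j<\infty$. By (C1) we can fix $0<\beta<\min\{1,\kappa_1\}$ such that $|\tau|+|\theta|\leq Ce^{-\beta|x|}$.
\\[1mm]
{\it Holomorphic extension.} For $x_0$ large let
$$
\Omega:=\big\{w=x+\im y\ :\ x>x_0\,,\ \ |y|<e^{\beta(x-x_0)}-1\big\}\,.
$$
We consider functions holomorphic in $\Omega$ and continuous in $\overline\Omega$, with the norms $\|f\|_\gamma:=\sup e^{\gamma\Re w}|f(w)|$. Define
\begin{align*}
f_0(w)&:=\sum_ja_j\int_{-\infty}^{x_0}e^{-\kappa_j(w-t)}N(t)\,\de t\,,\\
(\mathcal Gn)(w)&:=\sum_ja_j\Big(\int_{x_0}^we^{-\kappa_j(w-t)}n(t)\,\de t+\int_0^\infty e^{-\kappa_js}n(w+s)\,\de s\Big)\,.
\end{align*}
Since $|N(t)|\leq Ce^{-\beta t}$ on $\bR$, we have $\|f_0\|_\beta\leq C$ uniformly in $x_0$.

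We join $x_0$ to $w$ by the path $t=s+\im\lambda(e^{\beta(s-x_0)}-1)$, with $|\lambda|\leq1$. On this path $|\de t|\leq2e^{\beta(s-x_0)}\de s$. The $j$-th bracket is then at most $C\kappa_j^{-1}e^{-\beta x_0}e^{-\beta x}\|n\|_{2\beta}$, and so
$$
\|\mathcal Gn\|_\beta\leq Ce^{-\beta x_0}\|n\|_{2\beta}\,.
$$
Consider the map $(\tau,\theta)\mapsto(\tilde\tau,\tilde\theta)$ given by
$$
\tilde\theta:=-f_0-\mathcal G\mathcal N(\tau,\theta)\,,\qquad
\tilde\tau(w):=\int_0^\infty\big(g\tilde\theta-\mathcal N(\tau,\theta)\big)(w+s)\,\de s\,.
$$
Fix a large radius $C_1$, and then take $x_0$ large. Since $\mathcal N$ vanishes to second order, this map is a contraction of the ball of radius $C_1$ for the norm $\|\cdot\|_\beta$. It is also a contraction of the corresponding ball of continuous functions on $[x_0,\infty)$, where by \eqref{inteq} its fixed point is the solitary wave. Therefore $\tau$, $\theta$ and $S$ extend to bounded holomorphic functions in $\Omega$.
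\\[1mm]
{\it Asymptotic expansion.} Let $\mathcal A_\mu$ be the class of the bounded functions on $\bR$ which, as $x\to+\infty$, are the sum of $O(e^{-\mu x})$ and of finitely many terms $p(x)e^{-\nu x}$, with $p$ a polynomial and $0<\nu<\mu$. We know that $\tau,\theta\in\mathcal A_\beta$.

Suppose that $\tau,\theta\in\mathcal A_\mu$. Choose $\mu'\in(\mu+\frac\beta2,\mu+\beta)$ different from all the $\kappa_j$. Taylor's formula gives $N\in\mathcal A_{\mu'}$. Convolution with each of the finitely many $e^{-\kappa_j|x|}$ with $\kappa_j<\mu'$ preserves $\mathcal A_{\mu'}$, by direct integration.

The remaining part of $G$ is integrable against $e^{\mu'|x|}$. Convolution with it maps each term $p(x)e^{-\nu x}$, $\nu<\mu'$, to a term of the same form. It also preserves the bound $O(e^{-\mu'x})$ on the whole line. Hence, by \eqref{inteq}, $\tau,\theta\in\mathcal A_{\mu'}$.

By induction $\tau$, $\theta$, and so $S$, have complete expansions. By Cauchy's estimates all the derivatives of the remainders are bounded as $x\to+\infty$. By interpolation, the expansions can be differentiated term by term.
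\\[1mm]
{\it Injectivity.} Suppose that $P(\widehat S)=0$. Then $P(S)=O(e^{-\mu x})$ on the real axis for every $\mu$. For $x_1$ large, the map $\xi\mapsto\xi+\sqrt\xi+x_1$ sends $\{\Re\xi\geq0\}$ into $\Omega$, at distance at least $1$ from its boundary. So
$$
f(\xi):=P(S)\big(\xi+\sqrt\xi+x_1\big)
$$
is bounded and holomorphic in the right half plane, and continuous up to its boundary.

For every $\mu>0$ the function $e^{\mu\xi}f(\xi)$ is of exponential type, and is bounded on the imaginary axis and on the positive real axis. By the Phragm\'en-Lindel\"of principle it is bounded in both quadrants. By the same principle in the half plane, it is bounded by $\sup|f|$. Letting $\mu\to\infty$ we obtain $f=0$, and hence $P(S)=0$.
\end{proof}

\begin{footnotesize}
\begin{thebibliography}{99}

\bibitem{ADH} B. Adamczewski, T. Dreyfus, C. Hardouin, {\it Hypertranscendence and linear difference equations}. J. Amer. Math. Soc. 34, 475--503, 2021.

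\bibitem{Am} C. J. Amick, {\it Bounds for water waves}. Arch. Rational Mech. Anal. 99, 91--114, 1987.

\bibitem{AFT} C. J. Amick, L. E. Fraenkel, J. F. Toland, {\it On the Stokes conjecture for the wave of extreme form}. Acta Math. 148, 193--214, 1982.

\bibitem{Be} T. B. Benjamin, {\it Verification of the Benjamin-Lighthill conjecture about steady water waves}. J. Fluid Mech. 295, 337--356, 1995.

\bibitem{BMV} M. Berti, A. Maspero, P. Ventura, {\it On the analyticity of the Dirichlet-Neumann operator and Stokes waves}. Rend. Lincei Mat. Appl. 33, 611--650, 2022.

\bibitem{CS} W. Craig, P. Sternberg, {\it Symmetry of solitary waves}. Comm. Partial Differential Equations 13, 603--633, 1988.

\bibitem{Cr} G. D. Crapper, {\it An exact solution for progressive capillary waves of arbitrary amplitude}. J. Fluid Mech. 2, 532--540, 1957.

\bibitem{CT} S. C. Crew, P. H. Trinh, {\it New singularities for Stokes waves}. J. Fluid Mech. 798, 256--283, 2016.

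\bibitem{Da} T. V. Davies, {\it The theory of symmetrical gravity waves of finite amplitude. I}. Proc. Roy. Soc. London A 208, 475--486, 1951.

\bibitem{Gr} M. A. Grant, {\it The singularity at the crest of a finite amplitude progressive Stokes wave}. J. Fluid Mech. 59, 257--262, 1973.

\bibitem{HS} C. Hardouin, M. F. Singer, {\it Differential Galois theory of linear difference equations}. Math. Ann. 342, 333--377, 2008.

\bibitem{Survey} S. V. Haziot, V. M. Hur, W. A. Strauss, J. F. Toland, E. Wahl\'en, S. Walsh, M. H. Wheeler, {\it Traveling water waves -- the ebb and flow of two centuries}. Quart. Appl. Math. 80, 317--401, 2022.

\bibitem{Ho} O. H\"older, {\it Ueber die Eigenschaft der Gammafunction keiner algebraischen Differentialgleichung zu gen\"ugen}. Math. Ann. 28, 1--13, 1887.

\bibitem{HW} V. M. Hur, M. H. Wheeler, {\it Exact free surfaces in constant vorticity flows}. J. Fluid Mech. 896, R1, 2020.

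\bibitem{Il} Yu. S. Ilyashenko, {\it Finiteness theorems for limit cycles}. Amer. Math. Soc., Providence, 1991.

\bibitem{KN} G. Keady, J. Norbury, {\it Water waves and conjugate streams}. J. Fluid Mech. 70, 663--671, 1975.

\bibitem{Ki} W. Kinnersley, {\it Exact large amplitude capillary waves on sheets of fluid}. J. Fluid Mech. 77, 229--241, 1976.

\bibitem{Lewy} H. Lewy, {\it A note on harmonic functions and a hydrodynamical application}. Proc. Amer. Math. Soc. 3, 111--113, 1952.

\bibitem{Lu} P. M. Lushnikov, {\it Structure and location of branch point singularities for Stokes waves on deep water}. J. Fluid Mech. 800, 557--594, 2016.

\bibitem{ML} S. MacLane, {\it The universality of formal power series fields}. Bull. Amer. Math. Soc. 45, 888--890, 1939.

\bibitem{NR} D. P. Nicholls, F. Reitich, {\it On analyticity of travelling water waves}. Proc. Roy. Soc. A 461, 1283--1309, 2005.

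\bibitem{Pa} B. A. Packham, {\it The theory of symmetrical gravity waves of finite amplitude. II. The solitary wave}. Proc. Roy. Soc. London A 213, 238--249, 1952.

\bibitem{PT1} P. I. Plotnikov, J. F. Toland, {\it The Fourier coefficients of Stokes' waves}. In Nonlinear Problems in Mathematical Physics and Related Topics I, Kluwer, 303--315, 2002.

\bibitem{PT2} P. I. Plotnikov, J. F. Toland, {\it Convexity of Stokes waves of extreme form}. Arch. Ration. Mech. Anal. 171, 349--416, 2004.

\bibitem{Ru} L. A. Rubel, {\it A survey of transcendentally transcendental functions}. Amer. Math. Monthly 96, 777--788, 1989.

\bibitem{SW} W. A. Strauss, M. H. Wheeler, {\it Bound on the slope of steady water waves with favorable vorticity}. Arch. Ration. Mech. Anal. 222, 1555--1580, 2016.

\bibitem{Ta} S. Tanveer, {\it Singularities in water waves and Rayleigh-Taylor instability}. Proc. Roy. Soc. London A 435, 137--158, 1991.

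\end{thebibliography}
\end{footnotesize}

\end{document}
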